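\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\F{\mathbb F}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\h{\mathfrak h}
\def\X{\mathfrak X}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\newcommand{\face}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{KPZ fluctuations of entanglement in random CNOT circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
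We prove the Kardar--Parisi--Zhang scaling of entanglement growth, conjectured by Nahum--Ruhman--Vijay--Haah, for the brickwork circuit of uniformly random two-qubit permutation gates and for its analogue over any finite field. For a Haar random product initial state we compute the growth rate of the von Neumann entropy and show that its fluctuations have order $t^{1/3}$ and converge to the GUE Tracy--Widom law. The space-time limit is built from two independent directed landscapes. The proof rests on a local relation for dimensions of intersections of subspaces around a single gate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Summary}
Over the last decade random circuits have become the basic model for the spreading of entanglement in quantum many-body systems, see the review \cite{FKNV23}. One of the founding predictions of the subject is due to Nahum--Ruhman--Vijay--Haah \cite{NRVH17}. They conjectured that in one dimension the entanglement entropy across a cut grows like an interface in the Kardar--Parisi--Zhang (KPZ) class. Starting from a product state, its mean should behave as $vt+Bt^{1/3}$, its standard deviation as $Ct^{1/3}$, and its correlation length as $t^{2/3}$.

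For gates placed at random locations, \cite{NRVH17} reduces the problem to a classical growth model in two situations: when the local dimension is sent to infinity, and when the entropy is replaced by the logarithm of the Schmidt rank. At finite local dimension the conjecture is supported by the replica computation of Zhou--Nahum \cite{ZN19} and by simulations, see \cite{TR26} for recent ones. The leading order is described by the membrane picture of \cite{JHN18}, and it is known exactly for dual-unitary circuits and some of their generalizations, see \cite{RRC24}. To our knowledge, $t^{1/3}$ fluctuations of the von Neumann entropy have not been proved for any random circuit of fixed local dimension.

We prove the conjectured scaling for the brickwork circuit whose gates are uniformly random invertible affine maps of $\F^2$, where $\F$ is a field with $d$ elements. For qubits these gates form the group generated by CNOT and NOT, which consists of all $24$ permutations of the computational basis. The model is then the qubit case of the random permutation circuit of Bertini--Klobas--Kos--Malz \cite{BKKM24}, who studied its averaged purity; see also \cite{SMBKP25}. Our results go beyond these works in three ways.
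\begin{itemize}
\item They concern the von Neumann entropy itself, at fixed $d$, for Haar random product initial states. We find the constants $v,B,C$ and the limiting distribution.
\item They identify the space-time scaling limit. The exponents are the predicted ones, but the one-point law is GUE Tracy--Widom. A single KPZ interface with flat initial data would have the GOE law.
\item They include a version of the membrane formula which holds with logarithmic error for a typical realization of the circuit (Theorem \ref{variational}).
\end{itemize}
We do not treat Haar distributed gates or uniformly random Clifford gates, and we make no claim about the limit law for them.

Part of our method resembles that of Bufetov--Korotkikh \cite{BK21}. They found a \emph{local relation}, which expresses the joint $q$-moments of colored height functions after the addition of one vertex through the moments before it, and they used it in an induction on the domain. A similar relation holds in our circuit. The entropy is not a suitable height function, but it is controlled by two fields of ranks, and each of them satisfies a local relation (Proposition \ref{local}). Adding gates one at a time then shows that each field is the height function of a stochastic colored six vertex model. The same induction bounds the correlation between any observable of the first field and any observable of the second one by $1/d$.

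Two more steps are needed, because the two fields are driven by the same gates and we have no description of their joint law. We express the entropy through the fields by a second moment argument which uses only their marginal laws. We then upgrade the correlation bound to asymptotic independence. Here we rely on two deep results: the convergence of the colored vertex model to the Airy sheet, due to Aggarwal--Corwin--Hegde \cite{ACH24}, and the black noise property of the directed landscape, due to Himwich--Parekh \cite{HP24}.

\subsection{Statement of result}\label{statement}
Fix a prime power $d$ and a field $\F$ with $d$ elements. The \emph{sites} are the $2L$ half-integers in $(-L,L)$, and each site carries a copy of $\mathbb C^d$ with orthonormal basis $|c\rangle$, $c\in\F$. For every $(t,x)\in\Z^2$ with $t+x$ even and $|x|<L$, choose independently and uniformly $m_{t,x}\in GL_2(\F)$ and $b_{t,x}\in\F^2$. The \emph{gate} $(t,x)$ acts on the sites $x-\frac12,x+\frac12$ by
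\[
|c\rangle\mapsto|m_{t,x}c+b_{t,x}\rangle,\qquad c\in\F^2 .
\]
The gates with first coordinate $t$ form \emph{layer} $t$. Let $U_t$ be the unitary obtained by applying layers $1,\dots,t$ in this order. Layers $t\le0$ appear only in proofs.

Fix a nontrivial additive character $\varphi$ of $\F$ and define the Pauli operators by $\mathsf X^a|c\rangle=|c+a\rangle$, $\mathsf Z^b|c\rangle=\varphi(bc)|c\rangle$. The initial state is $\Psi=\bigotimes_j\psi_j$. We assume that the unit vectors $\psi_j$ are independent of each other and of the gates, and that
\begin{equation}\label{design}
\E\,|\langle\psi_j|\mathsf X^a\mathsf Z^b|\psi_j\rangle|^2=\frac1{d+1}\qquad\text{for all }(a,b)\ne(0,0).
\end{equation}
This holds for Haar random $\psi_j$. For $d=2$ it also holds for a uniform choice among the six stabilizer states, and for the deterministic state with Bloch vector $(1,1,1)/\sqrt3$.

Let $\varrho$ be the reduced density matrix of $U_t\Psi$ on the sites to the left of $x\in\Z$, and set
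\[
S_\alpha(t,x)=\frac{1}{1-\alpha}\log_d\Tr\varrho^\alpha .
\]
As usual, $S_1=-\Tr\varrho\log_d\varrho$ is the von Neumann entropy and $S_0=\log_d\operatorname{rank}\varrho$. Only the gates $(s,y)$ with $|y-x|\le t-s$, which form the \emph{cone} of $(t,x)$, affect these entropies. So the value of $L$ is irrelevant once $L>|x|+t$. In limits $T\to\infty$ we always take $L=T^2$. Define
\begin{equation}\label{constants}
v=\frac{\sqrt d-1}{\sqrt d+1},\qquad \sigma=\frac{(d-\sqrt d)^{1/3}}{\sqrt d+1},\qquad H_T=\sigma\,(T/2)^{1/3},\qquad W_T=\frac{2(\sqrt d+1)^2}{\sqrt d}\,H_T^2 .
\end{equation}
Throughout, $\chi$ denotes a GUE Tracy--Widom random variable. The directed landscape and the Airy sheet $\cS$ are recalled in Section \ref{background}.

\begin{theo}\label{main}
Assume \eqref{design}. For every $\alpha\in[0,2]$ we have
\begin{equation}\label{onepoint}
\frac{vT-S_\alpha(T,0)}{\sigma T^{1/3}}\longrightarrow\chi,\qquad T\to\infty,
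\end{equation}
in distribution and with all moments. More generally, let $\cL,\wt\cL$ be two independent directed landscapes. Then
\begin{equation}\label{process}
\frac{vtT-S_\alpha(\lfloor tT\rfloor,\lfloor xW_T\rfloor)}{H_T}\longrightarrow \X(t,x):=\max_{y\in\R}\big(\cL(0,y;t,x)+\wt\cL(0,y;t,x)\big)
\end{equation}
in distribution, jointly for any finite collection of triples $(\alpha,t,x)\in[0,2]\times(0,\infty)\times\R$. For fixed $t$ the process $\X(t,\cdot)$ has the law of $x\mapsto(2t)^{1/3}\cS\big((2t)^{-2/3}x,(2t)^{-2/3}x\big)$.
\end{theo}

In particular,
\[
\E S_1(T,0)=vT-\sigma\,\E[\chi]\,T^{1/3}+o(T^{1/3}),\qquad \Var S_1(T,0)\sim\sigma^2\Var(\chi)\,T^{2/3}.
\]
For qubits the growth rate is $v=3-2\sqrt2$ bits per layer. We also show that the operator entanglement of $U_T$ fluctuates as a sum of two independent copies of $\chi$, see Corollary \ref{operator}.

\subsection{Outline}
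Section \ref{background} collects the results which we use from the literature. In Section \ref{flags} we define the two fields attached to the circuit. Section \ref{localSec} contains the local relation and three of its consequences. In Section \ref{varSec} we express the entropy through the two fields, and in Section \ref{landSec} we find their joint scaling limit. Theorem \ref{main} is proved in Section \ref{proofSec}. Constants $c,C>0$ depend only on $d$ unless stated otherwise.

\section{Colored vertex model and directed landscape}\label{background}

In this section we recall the vertex model, its scaling limit, and the noise sensitivity of that limit.

\subsection{Vertex model}\label{vertexSec}
Consider up-right paths in the rectangle of vertices $(i,j)$ with $1\le i\le n$ and $k_0<j\le k_1$, one path on each edge. A path of color $j$ enters row $j$ from the left, and a path of color $k_0$ enters each column from below. In the stochastic colored six vertex model with parameters $q,z\in(0,1)$, normalized as in \cite{ACH24}, two paths of different colors cross at a vertex with probability $\frac{1-z}{1-qz}$ if the larger color enters horizontally, and with probability $\frac{q(1-z)}{1-qz}$ otherwise. If they do not cross, both turn.

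We only need $q=z=1/d$. In this case \emph{the larger color leaves vertically with probability $\frac1{d+1}$, whichever way it came in}. For $k_0\le k\le l\le k_1$ let $\h(k;n,l)$ be the number of paths of color $>k$ which leave column $n$ to the right in rows $\le l$. Joint laws of these height functions do not depend on $k_0$ and $k_1$.

\subsection{Directed landscape}
The Airy sheet $\cS(y,x)$ and the directed landscape $\cL(s,y;t,x)$, $s<t$, are the random continuous functions constructed in \cite{DOV22}. We write time coordinates first. We use the following properties, see \cite{DOV22}, \cite{DV21}.
\begin{enumerate}
\item[(L1)] $\cS(y,x)$ has the law of $\chi-(x-y)^2$. The functions $\cS(-y,-x)$ and $\cS(x,y)$ of $(y,x)$ have the law of $\cS$.
\item[(L2)] The function $\cL(s,y;s+\tau,x)$ of $(y,x)$ has the law of $\tau^{1/3}\cS(\tau^{-2/3}y,\tau^{-2/3}x)$. These functions are independent for non-overlapping time intervals.
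\item[(L3)] $\cL(r,z;t,x)=\max_y\big(\cL(r,z;s,y)+\cL(s,y;t,x)\big)$ for $r<s<t$.
\end{enumerate}

The next statement is the Airy sheet theorem of \cite{ACH24} for the vertex model, in the diagonal direction and at $q=z=1/d$. That paper counts the paths above a given row, which differs from $-\h$ by a deterministic term.

\begin{theo}[\cite{ACH24}]\label{ACH}
Put $k=\lfloor yW_{2n}\rfloor$ and $l=\lfloor xW_{2n}\rfloor$. As $n\to\infty$,
\[
\frac{vn+\frac{1+v}2(l-k)-\h(k;n,n+l)}{\sigma n^{1/3}}\longrightarrow\cS(y,x)
\]
in distribution, in the topology of locally uniform convergence in $(y,x)$.
\end{theo}

For the convergence of moments in \eqref{onepoint}, and only there, we also use a tail bound from \cite{DH24}:
\begin{equation}\label{tail}
\P\big(\h(0;n,n)\ge vn+rn^{1/3}\big)\le Ce^{-cr},\qquad n\ge1,\ r\ge0 .
\end{equation}

\subsection{Black noise}
For an interval $I$ let $\cF_I$ be generated by all $\cL(s,y;t,x)$ with $s,t\in I$. A square integrable function $f$ of $\cL$ is called \emph{linear} if $\E[f|\cF_{[r,s]}]+\E[f|\cF_{[s,t]}]=\E[f|\cF_{[r,t]}]$ for all $r<s<t$.

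\begin{theo}[\cite{HP24}]\label{HP}
The only linear function of the directed landscape is $0$.
\end{theo}

Fix an interval $J$ with dyadic endpoints, and for large $n$ let $\mathcal D_n$ be its partition into intervals of length $2^{-n}$. By (L2) and (L3), $L^2(\cF_J)=\bigotimes_{I\in\mathcal D_n}L^2(\cF_I)$. Splitting each factor into constants and mean zero functions gives the orthogonal decomposition $f=\sum_{A\subset\mathcal D_n}f_A$, where $f_A$ lies in the mean zero part of the factors $I\in A$ and in the constant part of the others. We need the following standard consequence of Theorem \ref{HP}, cf.\ \cite{Tsi04}.

\begin{lem}\label{sensitive}
For $f\in L^2(\cF_J)$ and $0<\rho<1$ we have $\sum_{\varnothing\ne A\subset\mathcal D_n}\rho^{|A|}\|f_A\|^2\to0$ as $n\to\infty$.
\end{lem}
\begin{proof}
We may assume $\E f=0$. Let $\Pi^k_nf=\sum_{|A|\ge k}f_A$. It is enough to show that $\Pi_n^kf\to f$ for each $k$.

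The functions $f-\Pi_n^2f=\sum_{I\in\mathcal D_n}\E[f|\cF_I]$ are projections of $f$ onto a decreasing sequence of subspaces. They converge to a function $g$ which satisfies the identity defining linearity for dyadic $r<s<t$. By continuity of $\cL$, each $\cF_I$ is generated by the dyadic intervals inside $I$, so $r$ and $t$ may be arbitrary. For arbitrary $s$ take dyadic $s'\uparrow s$ and $s''\downarrow s$ in
\[
\E[g|\cF_{[r,t]}]=\E[g|\cF_{[r,s']}]+\E[g|\cF_{[s',s'']}]+\E[g|\cF_{[s'',t]}].
\]
The middle term converges because the others do. Its limit is orthogonal to all the spaces $L^2(\cF_{[r,s']}\vee\cF_{[s'',t]})$, whose union is dense in $L^2(\cF_{[r,t]})$, so the limit is $0$. Thus $g$ is linear, $g=0$, and the claim holds for $k=2$.

Suppose that it holds for $k$. Then $f$ can be approximated by finite sums of products $\prod_{I\in A}g_I$, where $A\subset\mathcal D_m$, $|A|\ge k$, and $g_I\in L^2(\cF_I)$ has mean zero. The products $\prod_{I\in A}\Pi_n^2g_I$ converge to $\prod_{I\in A}g_I$ and lie in the range of $\Pi_n^{2k}$. So the claim holds for $2k$.
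\end{proof}

\section{Circuits and flags}\label{flags}

In this section we attach to the circuit two random pseudometrics on space-time.

The shifts $b_{t,x}$ can be moved to the end of the circuit, where they become a product of one-site unitaries. They affect no entropy, and from now on we set them to $0$. Layer $t$ is then given by a block diagonal matrix $g_t\in GL_{2L}(\F)$. Define $G_t$, $t\in\Z$, by $G_0=1$ and $G_t=g_tG_{t-1}$, so that $U_t|c\rangle=|G_tc\rangle$. Let $\F^{<x}$ and $\F^{>x}$ be the coordinate subspaces of $\F^{2L}$ spanned by the sites to the left and to the right of $x$. For a point $p=(t,x)\in\Z^2$ with $|x|\le L$ set
\[
E_p=G_t^{-1}\F^{<x},\qquad \wt E_p=G_t^{-1}\F^{>x}.
\]
If $(t,x)$ is not a gate, these subspaces are the same as at $(t-1,x)$. The formula
\[
\dist(V,V')=\tfrac12(\dim V+\dim V')-\dim(V\cap V')
\]
defines a metric on subspaces, because $\dim(V\cap V')+\dim(V'\cap V'')\le\dim V'+\dim(V\cap V'')$. Our two fields are
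\[
D(p,p')=\dist(E_p,E_{p'}),\qquad \wt D(p,p')=\dist(\wt E_p,\wt E_{p'}).
\]
Both satisfy the triangle inequality. They have three further properties.
\begin{enumerate}
\item[(D1)] They do not change if the normalization $G_0=1$ is replaced by $G_s=1$. In particular, their values between times $s\le t$ depend only on layers $s+1,\dots,t$.
\item[(D2)] By downward induction on $s$, the subspace $g_{s+1}^{-1}\cdots g_t^{-1}\F^{<x}$ lies between $\F^{<x-(t-s)}$ and $\F^{<x+(t-s)}$ and depends only on the gates in the cone of $(t,x)$. So, as long as these cones avoid the ends of the chain, the law of $D$ does not depend on $L$ and is invariant under translations by vectors with even coordinate sum.
\item[(D3)] For the standard bilinear form, $\wt E_p^\perp=G_t^{\mathsf T}\F^{<x}$ and $\dist(V^\perp,V'^\perp)=\dist(V,V')$. Hence $\wt D$ is the field $D$ of the circuit with gates $(m_{t,x}^{\mathsf T})^{-1}$. In particular, $D$ and $\wt D$ have the same law.
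\end{enumerate}

The sum of the two fields has a direct meaning. The \emph{operator entanglement} $S^{\rm op}(y;t,x)$ is the entanglement entropy of the state $d^{-L}\sum_c|c\rangle\otimes U_t|c\rangle$ between the input sites left of $y$ and output sites left of $x$ on one side, and the remaining sites on the other.

\begin{lem}\label{opLem}
For every R\'enyi index, $S^{\rm op}(y;t,x)=D((0,y),(t,x))+\wt D((0,y),(t,x))$.
\end{lem}
\begin{proof}
The state is the uniform superposition over the graph $\Gamma$ of $G_t$. Let $\Gamma_-,\Gamma_+\subset\Gamma$ consist of the vectors supported on the first and on the second side. Splitting $\Gamma$ into cosets of $\Gamma_-\oplus\Gamma_+$ gives a Schmidt decomposition with equal coefficients. So the entropy is
\[
2L-\dim\Gamma_--\dim\Gamma_+=2L-\dim(E_{(0,y)}\cap E_{(t,x)})-\dim(\wt E_{(0,y)}\cap\wt E_{(t,x)}).
\]
It remains to note that $\dim E_p+\dim\wt E_p=2L$ for every $p$.
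\end{proof}

\section{Local relation}\label{localSec}

In this section we describe the effect of one gate, and then draw three conclusions by adding gates one at a time.

\subsection{One gate}
For a subspace $V\subset\F^{2L}$ write $n_V(p)=\dim(V\cap E_p)$ and $\wt n_V(p)=\dim(V\cap\wt E_p)$. A \emph{chain} is a family of subspaces totally ordered by inclusion.

\begin{prop}\label{local}
Let $p=(t,x)$ be a gate and put $p_\pm=(t-1,x\pm1)$. Normalize $G_s=1$ for some $s<t$, and fix all gates except $p$. For any two fixed chains $\mathcal V,\wt{\mathcal V}$ there are Bernoulli variables $\xi,\wt\xi$ with mean $\frac1{d+1}$ and correlation coefficient $-d^{-1}$ or $d^{-2}$ such that for all $V\in\mathcal V$
\begin{equation}\label{localEq}
n_V(p)-n_V(p_-)=\begin{cases}0,& n_V(p_+)-n_V(p_-)=0,\\ \xi,& n_V(p_+)-n_V(p_-)=1,\\ 1,& n_V(p_+)-n_V(p_-)=2.\end{cases}
\end{equation}
For $V\in\wt{\mathcal V}$ the same relation holds with $\wt n_V,\wt\xi$ in place of $n_V,\xi$ and with $p_+$ and $p_-$ interchanged.
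\end{prop}
\begin{proof}
We have $E_{p_-}\subset E_p\subset E_{p_+}$ and $\wt E_{p_+}\subset\wt E_p\subset\wt E_{p_-}$. The matrix $G_{t-1}$ identifies both $E_{p_+}/E_{p_-}$ and $\wt E_{p_-}/\wt E_{p_+}$ with the plane $\F^2$ on which $m=m_{t,x}$ acts. Under these identifications $E_p$ becomes the line $\ell=m^{-1}\F e_1$ and $\wt E_p$ becomes $\wt\ell=m^{-1}\F e_2$. The pair $(\ell,\wt\ell)$ is uniform among the $d(d+1)$ ordered pairs of distinct lines.

Let $\overline V\subset\F^2$ be the image of $V\cap E_{p_+}$. It does not depend on $m$, and
\[
\dim\overline V=n_V(p_+)-n_V(p_-),\qquad\dim(\overline V\cap\ell)=n_V(p)-n_V(p_-).
\]
The spaces $\overline V$ with $V\in\mathcal V$ form a chain, so there is at most one line among them. Call it $\ell_0$, choosing it arbitrarily if there is none. Then \eqref{localEq} holds with $\xi=\mathbf 1_{\ell=\ell_0}$. In the same way we get a line $\wt\ell_0$ and $\wt\xi=\mathbf 1_{\wt\ell=\wt\ell_0}$. Finally, $\E\,\xi\wt\xi$ equals $0$ if $\ell_0=\wt\ell_0$ and $\frac1{d(d+1)}$ otherwise, which gives the two values of the correlation.
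\end{proof}

\begin{rem}
Let $q=1/d$, let $V_1\supset\dots\supset V_k$, and put $N_j(p)=|V_j\cap E_p|$. Averaging over the gate gives
\[
\E\prod_{j=1}^k\frac{N_j(p)}{N_j(p_+)}=\frac{q^k-q^2}{1-q^2}+\frac1{1+q}\sum_{j=1}^kq^{j-1}\frac{N_j(p_-)}{N_j(p_+)} .
\]
Indeed, if $a$ of the spaces $\overline{V_j}$ are planes and $b$ are lines, both sides equal $(q^{a+1}+q^{a+b})/(1+q)$. This is the local relation of \cite[Proposition 5.1]{BK21}, with spectral parameter $q^{-1}$ in the normalization used there. The case $k=1$ is analogous to the recursion for the averaged purity in \cite{NRVH17}. The link between flags over a finite field and the Hecke algebra goes back to Iwahori \cite{Iwa64}; for vertex models as random walks on that algebra see \cite{Buf20}. A heuristic description of stabilizer circuits by an exclusion process appears in \cite{NRVH17}.
\end{rem}

\subsection{Identification with the vertex model}
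We regard the gate $(i+j,i-j)$ as the vertex $(i,j)$ of the square lattice, and attach the point $\face{i,j}:=(i+j,i-j)$ to the face north-east of this vertex. For $p=\face{i,j}$ we have $p_-=\face{i-1,j}$ and $p_+=\face{i,j-1}$. The spaces $E$ on the two sides of an edge are nested, and their dimensions differ by one.

Call an edge \emph{$V$-occupied} if $n_V$ takes different values on its two sides. This property is preserved when $V$ is enlarged. The numbers of occupied incoming edges and of occupied outgoing edges at $p$ both equal $n_V(p_+)-n_V(p_-)$. Relation \eqref{localEq} says that a single particle leaves vertically exactly when $\xi=1$.

\begin{prop}\label{match}
Away from the ends of the chain, jointly in $k\le l$,
\[
D(\face{0,k},\face{n,l})\overset{\rm law}=\h(k;n,l)+\tfrac12(n+k-l).
\]
\end{prop}
\begin{proof}
Take a rectangle as in Section \ref{vertexSec} and normalize $G_{k_0}=1$. The spaces $V_k=E_{\face{0,k}}$, $k_0\le k\le k_1$, decrease with $k$. By (D2) they do not depend on the gates of the rectangle. Define the color of an edge as the least $k$ for which it is not $V_k$-occupied. Then the edge entering row $j$ has color $j$, and the edges entering from below have color $k_0$.

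Reveal the gates of the rectangle in the order of increasing $i+j$, applying Proposition \ref{local} to the chain $\{V_k\}$ at each step. Colors are conserved at each vertex, and the larger of two distinct colors leaves vertically with conditional probability $\frac1{d+1}$. This is the model of Section \ref{vertexSec}. Since $V_k\subset E_{\face{n,k}}$, counting the $V_k$-occupied edges on the right boundary gives
\[
\h(k;n,l)=\dim V_k-\dim(V_k\cap E_{\face{n,l}}).
\]
The claim follows from $\dim E_{\face{n,l}}-\dim V_k=n+k-l$.
\end{proof}

\subsection{Correlation of the two fields}

\begin{prop}\label{maxcorr}
Fix $s<t$. Let $f$ be a real function of the array $\big(D((s,y),(t,x))\big)_{y,x}$, and let $\wt f$ be a real function of the corresponding array for $\wt D$. Then
\[
|\Cov(f,\wt f)|\le d^{-1}\big(\Var f\cdot\Var\wt f\big)^{1/2}.
\]
\end{prop}
\begin{proof}
Normalize $G_s=1$ and reveal the gates of layers $s+1,\dots,t$ one at a time, layer by layer. Apply Proposition \ref{local} to the chains $\{\F^{<y}\}$ and $\{\F^{>y}\}$, and let $\xi_k,\wt\xi_k$ be the variables at step $k$. Let $A_k$ be the array of the numbers $n_{\F^{<y}}$ at all cuts $x$ after $k$ steps. Then $f$ is a function of the last array.

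By \eqref{localEq}, $A_k$ is a deterministic function of $A_{k-1}$ and $\xi_k$. The conditional law of $\xi_k$ given the earlier gates is always the same. Therefore the conditional expectation of $f$ given the first $k$ gates is a function of $A_k$, and its martingale increment is a predictable multiple of $\xi_k-\frac1{d+1}$. The same applies to $\wt f$, so
\[
f-\E f=\sum_k\beta_k\Big(\xi_k-\frac1{d+1}\Big),\qquad \wt f-\E\wt f=\sum_k\wt\beta_k\Big(\wt\xi_k-\frac1{d+1}\Big),
\]
where $\beta_k,\wt\beta_k$ depend on the first $k-1$ gates. With $\tau=d/(d+1)^2$ we obtain
\[
\Var f=\tau\sum_k\E\beta_k^2,\qquad\Var\wt f=\tau\sum_k\E\wt\beta_k^2,\qquad|\Cov(f,\wt f)|\le d^{-1}\tau\sum_k\E|\beta_k\wt\beta_k|.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{An exponential moment}

\begin{prop}\label{localization}
Let $t\ge0$, $|x|+t<L$, and let $0<\delta\le1$ satisfy $t\delta^3\le1$. Then
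\[
\E\exp\Big(\max_{|y|\le L}\Big\{\delta\Big(\frac{vt}2-D((0,y),(t,x))\Big)+c\delta^2|y-x|\Big\}\Big)\le C .
\]
\end{prop}
\begin{proof}
We take $c\le\frac12$, so the case $t=0$ is clear. Replacing $t$ by $t-1$ if necessary, assume that $(t,x)$ is a gate. The sites at time $0$ correspond to edges which are alternately horizontal and vertical. We say that an edge \emph{has parameter $\gamma$} if it is occupied with odds $e^\gamma\sqrt d$ when horizontal, and with odds $e^\gamma/\sqrt d$ when vertical.

Occupy the sites independently of each other and of the gates, with parameter $\gamma_-$ to the left of $x$ and $\gamma_+$ to the right. Here $\gamma_--\gamma_+=\delta$ and $|\gamma_\pm|\le2\delta$. Let $V$ be the coordinate subspace spanned by the occupied sites, and set
\[
h(p)=\tfrac12\dim E_p-n_V(p)=\dist(V,E_p)-\tfrac12\dim V .
\]
Let $N_{\rm in}$ count the occupied sites in $(x-t,x)$. Let $N_{\rm out}$ count the occupied edges among the $t$ vertical edges between the faces $(0,x-t),(1,x-t+1),\dots,(t,x)$. Then
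\[
J:=h(t,x)-h(0,x)=N_{\rm in}-N_{\rm out}.
\]
By \eqref{localEq}, the conditional law of $J$ given $V$ depends only on the sites in $(x-t,x+t)$.

A single particle leaves a vertex horizontally with odds $d$. Hence, if the two incoming edges are independent with parameter $\gamma$, so are the two outgoing edges. By induction over the gates of the cone, if all sites in $(x-t,x+t)$ had parameter $\gamma_+$, the edges counted by $N_{\rm out}$ would be independent with parameter $\gamma_+$. With respect to that law, the actual law of these sites has density $e^{\delta N_{\rm in}}Z(\gamma_+)/Z(\gamma_-)$, where
\[
Z(\gamma)=(1+e^\gamma\sqrt d)^{t'}(1+e^\gamma/\sqrt d)^{t-t'}
\]
and $t'=t/2+O(1)$ is the number of horizontal sites in $(x-t,x)$. Therefore
\[
\E e^{-\delta J}=\frac{Z(\gamma_+)}{Z(\gamma_-)}\Big(\frac{1+e^{\gamma_-}/\sqrt d}{1+e^{\gamma_+}/\sqrt d}\Big)^t=e^{t'(g(\gamma_+)-g(\gamma_-))},\qquad g(\gamma)=\log\frac{1+e^\gamma\sqrt d}{1+e^\gamma/\sqrt d}.
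\]
Since $g'(0)=v$ and $g''(0)=0$, we get
\begin{equation}\label{EJS}
\E e^{\delta(vt/2-J)}\le C .
\end{equation}

By the triangle inequality, $J\le h(0,y)-h(0,x)+D((0,y),(t,x))$ for every $y$. Take $(\gamma_-,\gamma_+)=(2\delta,\delta)$. Two adjacent sites to the right of $x$ then contain on average at least $1+2c\delta$ particles, so $\E[h(0,y)-h(0,x)]\le1-c\delta(y-x)$ for $y\ge x$. Jensen's inequality gives, for all $y\ge x$,
\[
\E[e^{-\delta J}\mid\text{gates}]\ge\exp\big(-\delta-\delta D((0,y),(t,x))+c\delta^2|y-x|\big).
\]
Together with \eqref{EJS} this bounds the maximum over $y\ge x$. For $y\le x$ take $(\gamma_-,\gamma_+)=(-\delta,-2\delta)$.
\end{proof}

\begin{rem}
The identity behind \eqref{EJS} is of the type found by Rains \cite{Rai00} and Emrah--Janjigian--Sepp\"al\"ainen \cite{EJS20}. For the six vertex model in a quadrant it is due to Landon--Sosoe \cite{LS23}.
\end{rem}

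\section{Variational formula}\label{varSec}

In this section we express the entropy of $U_t\Psi$ through the two fields. Fix $p=(t,x)$ with $t\ge0$, and write $a(y)=D((0,y),p)$ and $\wt a(y)=\wt D((0,y),p)$ for $|y|\le L$. Define $\theta\in(0,1)$ and $\kappa>0$ by $\theta=\frac{2\sqrt d}{d+1}=d^{-2\kappa}$, and set
\[
S^+=\min_y\big(a(y)+\wt a(y)\big),\qquad S^-=\min_{y,z}\big(a(y)+\wt a(z)+\kappa|y-z|\big).
\]

\begin{theo}\label{variational}
For $\alpha\in[0,2]$ we have $S_\alpha(p)\le S^+$ for every product initial state. Under \eqref{design} we also have
\[
\P\big(S_\alpha(p)\le S^--r\big)\le CL^3d^{-r},\qquad r\ge0 .
\]
\end{theo}

The lower bound relies on two lemmas. Let $N=2L$, and relabel the sites as $1,\dots,N$ and the cuts as $0,\dots,N$. Let $F_i$ be the span of the first $i$ coordinate vectors, and let $B$ be the group of invertible upper triangular matrices. If $k$ is the new label of the cut $x$, put
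\[
P=G_t^{-1}F_k,\qquad \wt P=G_t^{\mathsf T}F_k .
\]
By (D3) these subspaces have the same law, and
\begin{equation}\label{count}
|P\cap F_i|=d^{(k+i)/2-a(i)},\qquad|\wt P\cap F_i|=d^{(k+i)/2-\wt a(i)} .
\end{equation}

\begin{lem}\label{borel}
The law of $P$ is invariant under $B$.
\end{lem}
\begin{proof}
The space $P$ is obtained from the $B$-invariant space $F_k$ by successively applying independent uniform elements of copies of $GL_2(\F)$, each acting on two adjacent coordinates. So it suffices to consider one step $V\mapsto mV$, where the law of $V$ is $B$-invariant and $m$ acts on coordinates $j,j+1$. Let $B'\subset B$ consist of the matrices whose diagonal block at $j,j+1$ is the identity, and let $b'\in B'$ be uniform and independent of $m,V$. Then $mV$ has the law of $mb'V$. The matrix $mb'$ is uniform in the stabilizer of all $F_i$ with $i\ne j$, and this group contains $B$.
\end{proof}

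Let $P_i=(P\cap F_i)\setminus F_{i-1}$ for $i\ge1$, and $P_0=\{0\}$. Put $\omega=\frac1{d+1}$, and for $0\le m\le i\le N$ define
\begin{equation}\label{defM}
M_{i,m}(P)=\sum_{u,u'\in P_i}\ \prod_{l\le m}\omega^{\mathbf 1[(u_l,u'_l)\ne0]}\prod_{l>m}\omega^{\mathbf 1[u_l\ne0]+\mathbf 1[u'_l\ne0]},\qquad a_\kappa(m)=\min_j\big(a(j)+\kappa|j-m|\big).
\end{equation}

\begin{lem}\label{second}
We have $\E\big[M_{i,m}(P)\,d^{2a_\kappa(m)}\big]\le CNd^k$.
\end{lem}
\begin{proof}
For $i=0$ we have $M_{0,0}=1$ and $a_\kappa(0)\le a(0)=k/2$. Let $i\ge1$. The function $a$ does not change when $P$ is replaced by $bP$ with $b\in B$. By Lemma \ref{borel}, it is enough to fix $P$ and bound the average of $M_{i,m}(bP)$ over $b\in B$.

For $u,u'\in P_i$ write $u'=\zeta u+w$, where $\zeta\in\F^\times$ and $w\in P_j$ for some $j<i$. Some element of $B$ maps $(e_i,e_j)$ to $(u,w)$, where $e_0:=0$. Hence $(bu,bw)$ has the law of $(be_i,be_j)$. It follows that the pairs $((bu)_l,(bu')_l)$ are independent for different $l$. They are uniform on $\F^2$ for $l<j$, and uniform on the line spanned by $(1,\zeta)$ for $j<l<i$. Put $\lambda=\frac{1+(d-1)\omega}{d}=\theta/\sqrt d$. The factor with index $l$ in \eqref{defM} then has the following mean:
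\[
\begin{array}{c|cc}
&l\le m&l>m\\ \hline
l<j&\big(1+(d^2-1)\omega\big)/d^2=1/d&\lambda^2\\
j<l<i&\lambda&\big(1+(d-1)\omega^2\big)/d\le\lambda
\end{array}
\]
All other factors are at most $1$.

By \eqref{count}, the number of triples $(u,\zeta,w)$ with a given $j$ is at most $d^{1+k-a(i)-a(j)}\cdot d^{(i+j)/2}$. Distribute $d^{(i+j)/2}$ by giving $d$ to each $l\le j$ and $\sqrt d$ to each $j<l\le i$. After this, the indices $i$ and $j$ together contribute at most $d^{3/2}$. Every other $l\le\min(j,m)$ contributes $1$, and every other $l$ with $\min(j,m)<l<i$ contributes at most $\theta$. Since $2(i-\min(j,m))\ge|i-m|+|j-m|$, the average of $M_{i,m}(bP)$ is at most
\[
Cd^k\sum_{j<i}d^{-a(i)-a(j)}\theta^{\,i-\min(j,m)}\le Cd^k\sum_{j<i}d^{-a(i)-\kappa|i-m|}\,d^{-a(j)-\kappa|j-m|}\le CNd^{k-2a_\kappa(m)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{variational}]
We have $S_2\le S_\alpha\le S_0$, so we bound $S_0$ from above and $S_2$ from below.

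Split the columns of $G_t$ at a cut $i$ and its rows at the cut $k$, obtaining blocks $G^{11},G^{12},G^{21},G^{22}$. Then $\operatorname{rank}G^{21}=i-\dim(P\cap F_i)=a(i)+\frac{i-k}2$, and similarly $\operatorname{rank}G^{12}=\wt a(i)-\frac{i-k}2$. Write $\Psi=\Psi_1\otimes\Psi_2$ at the cut $i$. Decompose $\Psi_1$ according to the value of $G^{21}c_1$ on basis vectors $|c_1\rangle$, and $\Psi_2$ according to the value of $G^{12}c_2$. When these two values are fixed, the map
\[
(c_1,c_2)\mapsto(G^{11}c_1+G^{12}c_2,\ G^{21}c_1+G^{22}c_2)
\]
acts on $c_1$ and $c_2$ separately. So $U_t\Psi$ is a sum of at most $d^{a(i)+\wt a(i)}$ vectors which are products across the cut $k$. This proves $S_0\le S^+$.

For the lower bound, expand $\varrho$ in the orthogonal basis of Pauli operators $\mathsf X^u\mathsf Z^w$, $u,w\in F_k$. Since $U_t^*\mathsf X^uU_t=\mathsf X^{G_t^{-1}u}$ and $U_t^*\mathsf Z^wU_t=\mathsf Z^{G_t^{\mathsf T}w}$,
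\[
d^{-S_2}=\Tr\varrho^2=d^{-k}\sum_{u\in P,\ w\in\wt P}|\langle\Psi|\mathsf X^u\mathsf Z^w|\Psi\rangle|^2 .
\]
Averaging over $\Psi$ with \eqref{design}, we find
\[
\E[d^{-S_2}\mid\text{gates}]=d^{-k}\sum_{i,j=0}^NK_{i,j},\qquad K_{i,j}=\sum_{u\in P_i,\ w\in\wt P_j}\omega^{|\supp u\cup\supp w|}.
\]
Fix $i,j$ and put $m=\min(i,j)$. Let $\Omega$ contain each of $1,\dots,m$ independently with probability $\omega$, and set
\[
\phi_u=\mathbf 1\big[\supp u\cap[1,m]\subset\Omega\big]\,\omega^{|\supp u\cap(m,N]|}.
\]
In each term of $K_{i,j}$ one of $u,w$ vanishes beyond $m$, so the term equals $\E_\Omega\phi_u\phi_w$. Also $\E_\Omega\big(\sum_{u\in P_i}\phi_u\big)^2=M_{i,m}(P)$. The Cauchy--Schwarz inequality in $\Omega$ gives
\[
K_{i,j}\le M_{i,m}(P)^{1/2}M_{j,m}(\wt P)^{1/2}.
\]
We have $S^-\le a_\kappa(m)+\wt a_\kappa(m)$. So the Cauchy--Schwarz inequality in the gates and Lemma \ref{second}, applied separately to $P$ and to $\wt P$, give $\E[d^{S^-}K_{i,j}]\le CNd^k$. Summing over $i,j$ yields $\E\,d^{S^--S_2}\le CL^3$, and the claim follows from Markov's inequality.
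\end{proof}

\section{Two independent landscapes}\label{landSec}

This section is devoted to the joint scaling limit of the two fields. For lattice points $p=(s,y)$ and $p'=(t,x)$ set
\[
\cL_T(p,p')=\frac{v(t-s)/2-D(p,p')}{H_T},
\]
and define $\wt\cL_T$ from $\wt D$ in the same way. Both satisfy the reverse triangle inequality
\begin{equation}\label{reverse}
\cL_T(p,p'')\ge\cL_T(p,p')+\cL_T(p',p'').
\end{equation}
A sequence of lattice points $(t_T,x_T)$ \emph{approximates} $(t,x)\in\R^2$ if $(t_T/T,x_T/W_T)\to(t,x)$. One such sequence is $[t,x]_T:=(\lfloor tT\rfloor,\lfloor xW_T\rfloor)$.

\begin{theo}\label{two}
Let $p_T,p'_T$ approximate $(s,y),(t,x)$, where $s<t$. Then, jointly for any finite collection of such pairs,
\[
\big(\cL_T(p_T,p'_T),\ \wt\cL_T(p_T,p'_T)\big)\longrightarrow\big(\cL(s,y;t,x),\ \wt\cL(s,y;t,x)\big)
\]
in distribution, where $\cL$ and $\wt\cL$ are independent directed landscapes.
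\end{theo}

We first treat one field. Theorem \ref{ACH} concerns points on light rays of the circuit, and we pass to general points by the slow decorrelation argument of \cite{CFP12}.

\begin{lem}\label{one}
The convergence in Theorem \ref{two} holds for $\cL_T$ alone, and for $\wt\cL_T$ alone.
\end{lem}
\begin{proof}
By (D3) it is enough to consider $\cL_T$. Proposition \ref{match} gives, jointly in $k$ and $l$,
\begin{equation}\label{rays}
H_T\,\cL_T(\face{0,k},\face{n,n+l})\overset{\rm law}=vn+\tfrac{1+v}2(l-k)-\h(k;n,n+l).
\end{equation}

\emph{Step 1: one pair.} Moving a point with odd coordinate sum down by one layer changes $\cL_T$ by $O(H_T^{-1})$. After this and a translation, $p_T=\face{0,0}$ and $p'_T=\face{n,n+l}$, where $2n/T\to t-s$ and $l/W_T\to y-x$. By \eqref{rays} and Theorem \ref{ACH}, $\cL_T(p_T,p'_T)$ converges in law to $(t-s)^{1/3}\chi-(x-y)^2/(t-s)$.

\emph{Step 2: the choice of approximations does not matter.} Take two approximating pairs for the same $(s,y),(t,x)$. For small $\eps\in\{1,\frac12,\frac13,\dots\}$ let $o_T=[s+\eps,y]_T$ and $o'_T=[t-\eps,x]_T$. By Step 1, every subsequence has a further subsequence along which all the variables below converge jointly in law. Let $Y,Y'$ be the limits for the two pairs, and let $Y_\eps$ be the limit of $\cL_T(o_T,o'_T)$.

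By \eqref{reverse}, $Y-Y_\eps$ is at least the sum of two variables with the law of $\eps^{1/3}\chi$. Thus $(Y_\eps-Y)_+\to0$ in probability as $\eps\to0$, while $Y_\eps\to Y$ in law. For $\Delta=\arctan Y_\eps-\arctan Y$ this gives $\E|\Delta|=2\E\Delta_+-\E\Delta\to0$. So $Y_\eps\to Y$ in probability. The same holds for $Y'$, and $Y=Y'$. Hence the values of $\cL_T$ on the two pairs differ by $o(1)$ in probability.

\emph{Step 3: several pairs.} For fixed $s<t$, use the translates of $\face{0,\lfloor-yW_T\rfloor}$ and $\face{n,n+\lfloor-xW_T\rfloor}$ by $(2\lfloor sT/2\rfloor,0)$, where $n=\lfloor(t-s)T/2\rfloor$. Then \eqref{rays}, Theorem \ref{ACH} and (L1) give convergence to $\cL(s,y;t,x)$ jointly for finitely many $(y,x)$. By Step 2 we may use the points $[s,y]_T$, $[t,x]_T$ instead.

Now fix times $t_0<\dots<t_r$ and a countable dense set of positions, and take a subsequential limit of all the corresponding values of $\cL_T$. By (D1), the limits for consecutive times are independent rescaled Airy sheets. By \eqref{reverse}, each limit for non-consecutive times is at least the composition (L3) of these sheets. By Step 1 it has the same law as this composition, so the two are equal almost surely.
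\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
By Step 2 above we may use the points $[t,x]_T$. Let $(t,x)$ range over a countable set containing the given points and all dyadic points, and take a subsequential joint limit of $\cL_T$ and $\wt\cL_T$. By Lemma \ref{one} it extends to a pair of directed landscapes $\cL,\wt\cL$. We have to show that they are independent.

For an interval $I=[s,t]$ with dyadic endpoints, let $\cG_I\subset\cF_I$ be generated by $\cL(s,\cdot\,;t,\cdot)$, and let $\wt\cG_I$ be generated by $\wt\cL(s,\cdot\,;t,\cdot)$. By (D1), the $\sigma$-algebras $\cG_I\vee\wt\cG_I$ are independent for non-overlapping intervals. Proposition \ref{maxcorr} passes to the limit for bounded continuous functions of finitely many values. By density,
\begin{equation}\label{limitCorr}
|\E\,g\wt g|\le d^{-1}\|g\|\,\|\wt g\|\qquad\text{for all mean zero }g\in L^2(\cG_I),\ \wt g\in L^2(\wt\cG_I).
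\end{equation}

Let $f$ and $\wt f$ be bounded functions of finitely many values of $\cL$ and $\wt\cL$, respectively, at dyadic points with times in an interval $J$. By (L3), for large $n$ we have $f\in\bigotimes_{I\in\mathcal D_n}L^2(\cG_I)$. Its components $f_A$ lie in the same space, and similarly for $\wt f$. Independence over $I$ shows that $\E f_A\wt f_{A'}=0$ for $A\ne A'$. It also shows that for $A=A'$ the pairing is the tensor product over $I\in A$ of the pairings in \eqref{limitCorr}. Norms of Hilbert space operators multiply under tensor products, so
\[
|\Cov(f,\wt f)|\le\sum_{A\ne\varnothing}d^{-|A|}\|f_A\|\,\|\wt f_A\|\le\|\wt f\|\Big(\sum_{\varnothing\ne A\subset\mathcal D_n}d^{-2|A|}\|f_A\|^2\Big)^{1/2}.
\]
By Lemma \ref{sensitive} the right-hand side tends to $0$ as $n\to\infty$. Hence $\Cov(f,\wt f)=0$. Since the landscapes are continuous, they are independent.
\end{proof}

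\begin{rem}
Tensorization of correlation bounds goes back to Witsenhausen \cite{Wit75}, and the sensitivity of a black noise to perturbations is due to Tsirelson, see \cite{Tsi04}. In \cite{HP24} blackness is used to decouple the landscape from its driving noise. For related results on temperature chaos see \cite{GGH26}.
\end{rem}

Lemma \ref{opLem} and Theorem \ref{two} immediately give the following.

\begin{cor}\label{operator}
The variables $\big(vT-S^{\rm op}(0;T,0)\big)/H_T$ converge in law to the sum of two independent copies of $\chi$.
\end{cor}

\begin{rem}
The limit shape theorem of \cite{BCG16} states that $\h(0;n,l)\sim(\sqrt{dl}-\sqrt n)^2/(d-1)$ in probability when $n\to\infty$ and $l/n$ has a limit in $(d^{-1},d)$. With Proposition \ref{match} and Lemma \ref{opLem}, this determines the membrane tension of \cite{JHN18} for our circuit:
\[
\frac{S^{\rm op}(0;T,\lfloor uT\rfloor)}T\longrightarrow\frac{d+1-2\sqrt{d(1-u^2)}}{d-1}\quad\text{in probability},\qquad|u|<\frac{d-1}{d+1}.
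\]
\end{rem}

\section{Fluctuations of the entropy}\label{proofSec}

In this section we prove Theorem \ref{main}. We begin with its last assertion. By (L1) and (L2), the function $\wt\cL(0,y;t,x)$ of $(x,y)$ has the law of $\cL(-t,x;0,y)$, and both are independent of $\cL(0,\cdot\,;t,\cdot)$. By (L3), $\X(t,\cdot)$ has the law of $x\mapsto\cL(-t,x;t,x)$, as claimed. In particular,
\begin{equation}\label{lawX}
\X(t,x)\overset{\rm law}=(2t)^{1/3}\chi .
\end{equation}

Fix $t>0$ and $x\in\R$, and let $p=(t_T,x_T)=[t,x]_T$. Define
\[
X_T=\frac{vt_T-S^-}{H_T}=\max_{y,z}\Big(\cL_T((0,y),p)+\wt\cL_T((0,z),p)-\frac{\kappa|y-z|}{H_T}\Big).
\]
Theorem \ref{two} controls only finitely many $y$ and $z$ at once. To handle the maximum we step back in time, a device used in last passage percolation in \cite{BSS14}.

\begin{lem}\label{upper}
For every $r\in\R$ we have $\limsup_{T\to\infty}\P(X_T\ge r)\le\P((2t)^{1/3}\chi\ge r)$.
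\end{lem}
\begin{proof}
Apply Proposition \ref{localization} to both fields with $\delta=t_T^{-1/3}$. Since $\delta H_T$ and $\delta^2W_T$ have positive finite limits, there are random variables $R_T\ge0$ with $\E e^{cR_T}\le C$ such that
\begin{equation}\label{envelope}
\max\big\{\cL_T((0,y),p),\ \wt\cL_T((0,y),p)\big\}\le R_T-c\,|y-x_T|/W_T\qquad\text{for all }y .
\end{equation}
Here the constants also depend on $t$. The choice $y=z=x_T$ bounds $X_T$ from below by a tight sequence. Let $(y^*,z^*)$ be the lexicographically first maximizer; it depends only on layers $1,\dots,t_T$. By \eqref{envelope}, the variables $y^*/W_T$ and $|y^*-z^*|/H_T$ are tight. Since $H_T/W_T\to0$, for any $\eps>0$ there is $K$ such that the event
\[
\mathcal E=\big\{|y^*|\le KW_T,\ |y^*-z^*|\le\tfrac12\eps^{2/3}W_T\big\}
\]
has probability at least $1-\eps$ for large $T$.

Let $\hat y$ be a point of $\eps^{2/3}\Z$ nearest to $y^*/W_T$, and put $o=[-\eps,\hat y]_T$. By \eqref{reverse},
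\begin{equation}\label{stepback}
\cL_T(o,p)+\wt\cL_T(o,p)\ge X_T+\cL_T(o,(0,y^*))+\wt\cL_T(o,(0,z^*)).
\end{equation}
On $\mathcal E$, the point $\hat y$ lies in a fixed finite set, and both $y^*/W_T$ and $z^*/W_T$ are within $\eps^{2/3}$ of it.

Condition on the positive layers. By (D1), the last two terms of \eqref{stepback} then depend only on the layers $\le0$, which are independent of the conditioning. Lemma \ref{one} allows arbitrary approximating sequences, so its one-point convergence is uniform over the possible values of $\hat y,y^*,z^*$. For $|y-\hat y|\le\eps^{2/3}$, the variable $\cL(-\eps,\hat y;0,y)$ stochastically dominates $\eps^{1/3}(\chi-1)$. Hence on $\mathcal E$ each of the two terms is below $-\eps^{1/4}$ with conditional probability at most $\P(\chi-1\le-\eps^{-1/12})+o(1)$.

On $\mathcal E$, the left-hand side of \eqref{stepback} is at most its maximum over the finite set of possible $\hat y$. By Theorem \ref{two} and \eqref{lawX}, this maximum converges in law to a variable dominated by $(2t+2\eps)^{1/3}\chi$. Altogether,
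\[
\limsup_{T\to\infty}\P(X_T\ge r)\le\P\big((2t+2\eps)^{1/3}\chi\ge r-2\eps^{1/4}\big)+2\,\P\big(\chi-1\le-\eps^{-1/12}\big)+\eps .
\]
It remains to let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y_T=(vt_T-S_\alpha(p))/H_T$. By Theorem \ref{variational} with $L=T^2$,
\begin{equation}\label{sandwich}
\max_y\big(\cL_T((0,y),p)+\wt\cL_T((0,y),p)\big)\le Y_T\le X_T+\Delta_T,
\end{equation}
where $\Delta_T\ge0$ and $\P(\Delta_T\ge r)\le CT^6d^{-rH_T}$ for $r>0$. In particular, all moments of $\Delta_T$ tend to $0$, and $Y_T$ is tight.

Take a subsequential joint limit of the variables $Y_T$ for the given triples $(\alpha,t,x)$, together with $\cL_T$ and $\wt\cL_T$ on a countable set containing the points $(t,x)$ and all rational points. Denote the limit of $Y_T$ by $Y$. Theorem \ref{two} and the first inequality in \eqref{sandwich} give
\[
Y\ge\sup_{y\in\mathbb Q}\big(\cL(0,y;t,x)+\wt\cL(0,y;t,x)\big)=\X(t,x)\quad\text{almost surely}.
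\]
The second inequality, Lemma \ref{upper} and \eqref{lawX} show that $Y$ is stochastically dominated by $\X(t,x)$. Therefore $Y=\X(t,x)$ almost surely, for each of the triples. This proves \eqref{process}. Since $2^{1/3}H_T=\sigma T^{1/3}$, it also proves convergence in law in \eqref{onepoint}.

For the moments take $p=(T,0)$. By \eqref{envelope} and \eqref{sandwich},
\[
\cL_T((0,0),p)+\wt\cL_T((0,0),p)\le Y_T\le2R_T+\Delta_T .
\]
Each moment of the right-hand side is bounded in $T$. By \eqref{rays} and \eqref{tail}, so is each moment of the negative part of the left-hand side. Hence all powers of $Y_T$ are uniformly integrable, and the moments converge.
\end{proof}

\end{document}
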